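\documentclass[11pt]{article}
\usepackage{times}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\newcommand\req[1]{(\ref{#1})}
\newcommand{\qed}{\hbox{\rule{6pt}{6pt}}}
\newenvironment{proof}[1][]{\paragraph{Proof{#1}}}{\hfill\qed\medskip\par}
\newcommand\eps{\varepsilon}
\newcommand\tO{\widetilde O}
\newcommand\E{\mathop{\mathbb E}\nolimits}
\newcommand\pE{\widetilde{\mathbb E}}
\newcommand\cB{\mathcal B}
\newcommand\cH{\mathcal H}
\newcommand\cI{\mathcal I}
\newcommand\cJ{\mathcal J}
\newcommand\cS{\mathcal S}
\newcommand\ip[2]{\langle #1,#2\rangle}

\begin{document}
\title{Coloring $C_7$-colorable graphs with $n^{\varepsilon}$ colors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
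We study 3-colorable graphs whose coloring has some slack: their circular
chromatic number is at most a fixed constant below $12/5$. This includes all
graphs with a homomorphism to the 7-cycle. For every $\eps>0$, we color such
graphs with $O(n^\eps)$ colors in randomized time
$2^{2^{(\log\log n)^{O(1)}}}$, which is slightly above quasi-polynomial.
The known polynomial-time algorithms stop at a fixed power of $n$ for every
odd cycle, and so must any algorithm that relies on a vector coloring alone.
Our result does not cover all 3-colorable graphs.
\end{abstract}

\section{Introduction}
Suppose that you are seating guests at a large round table, and that enemies
must sit far apart. If they must sit exactly opposite each other, your task is
easy, since each guest you place dictates the places of his enemies. This is
2-coloring. If they only have to be a third of the table apart, it is
3-coloring. In between, you could ask for a fraction $q/p$ of the table. Such
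a seating is a {\em circular $p/q$-coloring}. For $p/q=2+1/k$, it amounts to a
homomorphism to the odd cycle $C_{2k+1}$. The problem is NP-hard as soon as
$p/q>2$ \cite{HN90}. So suppose that a seating is promised to exist. Into how
few peaceful groups can you split the guests?

For 3-colorable graphs with $n$ vertices, this question has a long history.
Wigderson \cite{Wig83} used $O(n^{1/2})$ colors at STOC'82, and Blum
\cite{Blum94} used $\tO(n^{3/8})$ at FOCS'90. Karger, Motwani, and Sudan
\cite{KMS98} brought in semi-definite programming (SDP) at FOCS'94 and reached
$\tO(n^{1/4})$. The exponent was lowered to $0.2072$ in
\cite{BK97,ACC06,Chl07}. At FOCS'12, Kawarabayashi and Thorup \cite{KT12}
revived the combinatorial side with a recursion over sparse cuts, which
eventually led to the exponent $0.19747$ \cite{KT17,KTY24}. A series of SDP
improvements began this year with Bansal, Huang, and Lee \cite{BHL26}. The
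best published bound is $O(n^{0.1537})$, by Deguchi, Kawarabayashi, Yoneda, and
Yoneda \cite{DKYY26}.

The lower bounds are far below. Coloring a 3-colorable graph with any constant
number of colors was recently proved NP-hard \cite{FMW26,OAI26}. The hard
instances in \cite{OAI26} have a circular $8/3$-coloring. For every odd cycle,
topological methods show that it is NP-hard to find a coloring with three
\cite{KO19} or four \cite{AFOTW25} colors.

The question behind all this work is whether the exponent can be driven to
zero. To our knowledge, this was not known in time anywhere near polynomial for
any $p/q>2$. Slack does make the exponent smaller. For example, a
$C_7$-colorable graph has vector chromatic number below $2.11$, so
\cite{DKYY26} colors it with $O(n^{0.0268})$ colors. However, Feige, Langberg,
and Schechtman \cite{FLS04} showed for every real $k>2$ that vector
$k$-colorable graphs may need $n^{\Omega(1)}$ colors.

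In this paper, we drive the exponent to zero for every fixed $p/q<12/5$,
hence for $C_7$ and all longer odd cycles. For every $\eps>0$, we find a
coloring with $O(n^\eps)$ colors in randomized time
\[2^{2^{(\log\log n)^{O(1)}}}.\]
For comparison, quasi-polynomial time is $2^{2^{O(\log\log n)}}$. We fall
short of the full question in two ways: the time is not polynomial, and we
reach neither $C_5$ nor the triangle. Also, the constant $O(1)$, which depends
on $\eps$ and $p/q$, comes from a compactness argument, and we give no explicit
bound on it.

\paragraph{Techniques}
We use a high level of the Lasserre hierarchy \cite{Las01}. If the SDP vectors
lie near a space of small dimension, then conditioning on a few vertices
determines them \cite{BRS11,GS11,AG11}. We cannot arrange this for the colors.
We arrange it instead for the {\em winding numbers}, which count how often a
closed walk goes around the table. These were used for hardness in
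\cite{KO19}. They suffice for us because seatings with the same winding
numbers can be averaged.

First, like \cite{KT12}, we recurse over sparse cuts. We find them with
truncated random walks as in \cite{ABS15}, and we charge them on a
$\log\log$ scale as in \cite{Sey95}. From this we deduce that certain
projections, each describing what a neighbor knows about the coloring,
{\em commute}. Next, each neighbor of a vertex knows its seat up to a small
real error. We show that commutation lets us remove all these errors at once.
This is where we need the slack. As a result, the winding numbers depend only on
information common to all the neighbors, in the spirit of G\'acs and K\"orner
\cite{GK73}. Grouping the vertices by this information, we get cells that we
can color, while each vertex has neighbors in only a few cells.

\section{Preliminaries including ingredients from SDP}\label{sec:prelim}
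We fix integers $p,q$ with $2<p/q<12/5$ and put
\begin{equation}\label{eq:eta}
\eta=1/2-q/p<1/12.
\end{equation}
The input is a graph $G=(V,E)$ with $n$ vertices. A {\em seating\/} gives each
vertex $u$ a {\em seat\/} $c(u)\in\frac1p\mathbb Z/\mathbb Z$. Let $[t]$ be the
representative of $t$ modulo 1 in $[-1/2,1/2)$. For one orientation $(u,v)$ of
each edge, we define $d(u,v)=[c(u)-c(v)-1/2]$, and we put $d(v,u)=-d(u,v)$. In
both directions we then have
\begin{equation}\label{eq:d}
c(u)-c(v)\equiv 1/2+d(u,v)\pmod 1.
\end{equation}
The edge is {\em violated\/} if $|d(u,v)|>\eta$. We are promised that some
seating violates no edge.

Let $D_a(n)=\lceil\exp((\ln\ln n)^a)\rceil$. A quantity is {\em small\/} if it
is at most $D_a(n)$ for some constant $a$. A small quantity remains small when
raised to a power $O(\log\log n)$. Our goal is a running time exponential in a
small quantity.

\paragraph{The relaxation}
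A {\em local function\/} on $S\subseteq V$ is a real function of the seats of
$S$. A {\em polynomial\/} of degree $r$ is a sum of local functions on sets of
size at most $r$. Its {\em weight\/} is the least sum of their maximum absolute
values. A {\em pseudo-expectation of order $D$\/} is a linear functional $\pE$
on the polynomials of degree $2D$ such that $\pE\,1=1$, $\pE\,x^2>0$ for all
non-zero $x$ of degree $D$, and $\pE\,1_{\{uv\text{ is violated}\}}\leq 2^{-n}$
for all edges $uv$. This SDP is strictly feasible: mix the promised seating with
a uniformly random one, the latter with probability $2^{-n-1}$. The ellipsoid
method therefore finds a solution in time $n^{O(D)}$.

On sets of at most $D$ vertices, $\pE$ gives consistent distributions of seats.
All probabilities and conditional expectations of seats refer to these. We give
polynomials the inner product $\pE\,xy$. If $\phi$ is local and $|\phi|\leq1$,
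then $1-\phi^2$ is the square of a local function. Thus, as long as the degrees
stay below $D$, multiplication by $\phi$ does not increase norms. It follows
that if such a $\phi$ vanishes unless one of $O(1)$ edges is violated, then
\begin{equation}\label{eq:zero}
\pE\,(\phi x)^2\leq 2^{-n}n^{O(1)}\quad\text{for all $x$ of weight $n^{O(1)}$}.
\end{equation}

\paragraph{Progress}
As in Blum \cite{Blum94}, we make progress by finding a large independent set.
A {\em procedure\/} is a randomized algorithm that, for some constant $a$, runs
in time $\exp(D_a(n))$ and has access to $G$ and to the distributions on sets of
at most $D_a(n)$ vertices. Its random bits come from finitely many of an
infinite supply of independent {\em tapes}, which are shared by all procedures.
We can run one procedure on the output of another. Sampling is done within
statistical distance $2^{-n}$, which affects none of the limits below.

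A {\em test sequence\/} is a sequence of inputs $(G_i,\pE_i)$, where $G_i$ has
$n_i\geq i$ vertices and $\pE_i$ has order $D_i(n_i)$. Any fixed procedure can be
run on all but finitely many of them.

\begin{lemma}\label{lem:progress}
Let $0<\eps<1$. Suppose that for every test sequence there is a procedure that,
for infinitely many $i$, outputs an independent set of $G_i$ of expected size
at least $n_i^{1-\eps}$. Then, with high probability, we can color any graph
satisfying the promise with $O(n^\eps)$ colors in time exponential in a small
quantity.
\end{lemma}
\begin{proof}
List all procedures so that the $i$th has $a\leq i$. We claim that for some $i$,
on every input with $n\geq i$ and order $D_i(n)$, one of the first $i$ procedures
achieves expected size $n^{1-\eps}$. Otherwise we could pick a counterexample for
each $i$, getting a test sequence that contradicts the hypothesis.

Fix such an $i$. We solve the SDP and run each of the first $i$ procedures $n^2$
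times. With high probability we get an independent set of size $n^{1-\eps}/2$.
We give it a color, remove it, and repeat, still with $n^2$ trials each time. This
uses $O(n^\eps)$ colors.
\end{proof}

From now on we fix a test sequence and drop the subscript $i$. Limits are taken
along a fixed non-principal ultrafilter, so every bounded sequence has a limit.
Constants never depend on $i$.

\paragraph{Points, indices, and matchings}
It is convenient to have many copies of each vertex. For a constant $j$, the
{\em points of level $j$\/} are the elements $\omega$ of
$\Omega_j=V\times\{1,\ldots,n\}^j$. We write $v(\omega)$ for the vertex of
$\omega$. Points are {\em adjacent\/} if their vertices are. An object defined on
one level is carried to the higher levels by ignoring the extra coordinates.

An {\em index\/} $I$ is a partition of some $\Omega_j$ computed by a procedure,
and $I(\omega)$ is the class of $\omega$. Examples are $v$ and the partition of
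$\Omega_j$ into single points, which we also denote $\Omega_j$. The common
refinement of $I$ and $J$ is $(I,J)$. We define
\[h(I|J)=\lim \E\, H(I|J)/\ln n .\]
Here $H$ is the conditional entropy for a uniformly random point with the tapes
fixed, and the expectation is over the tapes. We define $h(I)$ likewise. The
usual entropy inequalities hold for $h$, and refining an index by one bit changes
no value of $h$.

A {\em matching\/} $\sigma$ is an involution of some $\Omega_j$, computed by a
procedure, such that each point is either fixed or {\em matched\/} to an adjacent
point. On higher levels it leaves the extra coordinates alone. It
{\em preserves\/} $I$ if $I(\sigma\omega)=I(\omega)$ for all $\omega$.

\paragraph{Fields}
A {\em field\/} $x$ assigns a polynomial $x(\omega)$ to each point of some level,
for each input in the sequence. Uniformly, these polynomials must have degree
$O(1)$, weight $n^{O(1)}$, and norm $O(1)$. A field may depend on finite parts of
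finitely many tapes. It need not be computable, since fields are used only in the
analysis. For a matching $\sigma$, we have the field $d_\sigma$ given by
$d(v(\omega),v(\sigma\omega))$ at matched points and $0$ at fixed points. We put
\[\ip xy=\lim\E\,\pE\,x(\omega)y(\omega),\]
averaging over the tapes and the points. Dividing out the fields of norm zero and
completing, we get a Hilbert space $\cH$. Composition with a matching is a unitary
operator on $\cH$.

A field $x$ has {\em low rank over\/} an index $C$ if the values of $x$ on each
class of $C$ span a space of uniformly small dimension. For a finite set $\cI$ of
indices, or a single index, let $L(\cI,s)$ be the set of fields that have low rank
over some index $C$ with $h(C|I)\leq s$ for all $I\in\cI$. This set is closed under
scaling, and common refinement gives
\begin{equation}\label{eq:add}
L(\cI,s)+L(\cI,s')\subseteq L(\cI,s+s').
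\end{equation}

\section{Our coloring algorithm}\label{sec:alg}
Fix a rational $\gamma$ with $0<82\gamma\leq\eps$. The algorithm is built on a
coarse index $K$ and a finer index $Q$, whose classes we call {\em cells}.

\begin{proposition}\label{prop:cells}
There is a constant $\ell\geq1$ such that for every $\tau>0$ we can find the
following: an index $K$, an index $Q$ refining $K$, and a procedure giving each point
$\omega$ a walk $W(\omega)$ in $G$. The walk has length at most $\ell$ and leads from
$v(\omega)$ to a vertex depending only on $Q(\omega)$. With $\zeta(\omega)$ denoting the
sum of $d$ along $W(\omega)$, we have:
\begin{enumerate}
\item[(i)] $h(K\circ\sigma\,|\,v)\leq2\gamma$ for every matching $\sigma$.
\item[(ii)] $h(Q\circ\sigma\,|\,Q)\leq\gamma$ for every matching $\sigma$ preserving $K$.
\item[(iii)] For every matching $\sigma$ preserving $Q$, the field
$d_\sigma+\zeta\circ\sigma-\zeta$ is within distance $\tau$ of a field in $L(K,\tau)$.
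\end{enumerate}
\end{proposition}
Conditions (i) and (ii) say that a point has neighbors in few cells. The field in
(iii) is the sum of $d$ along a closed walk, so it is a winding number up to a known
shift. The proposition is proved in Sections \ref{sec:split}--\ref{sec:cells}. Here
we turn it into a procedure for Lemma~\ref{lem:progress}. We pick a rational
$\delta\leq10^{-5}$ with $\ln(1/\delta)\geq4/\gamma$, put $\beta=2\ell^2/\gamma$, and
apply the proposition with $\tau=\delta^2/(2\beta)\leq\delta$.

\paragraph{Coloring a cell}
Let $Z(\omega)=\zeta(\omega)+|W(\omega)|/2$. Then $|Z|\leq\ell$. By \req{eq:d},
$Z(\omega)$ is congruent modulo 1 to the seat of $v(\omega)$ minus the seat at the end
of its walk.

A {\em seeded index\/} is an index $X$ refining $Q$, together with a procedure giving
each class of $X$ a small set of vertices, its {\em seeds}. Let $F(\omega)$ be the
conditional expectation of $Z(\omega)$ given the seats of the seeds of $X(\omega)$.
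The {\em energy\/} is $\lim\E\,\pE\,F^2\in[0,\ell^2]$, and the {\em score\/} is the
energy minus $\beta\,h(X|Q)$. We fix a seeded index whose score is within $\delta^2$ of
the supremum. Since $Q$ with no seeds has non-negative score,
\begin{equation}\label{eq:X}
h(X|Q)\leq(\ell^2+\delta^2)/\beta\leq\gamma.
\end{equation}
Let $\Omega_j$ be a level on which $K$, $X$, and the walks are defined. A
{\em trial\/} in a class of $X$ samples the seats of its seeds, and then colors each
point $\omega$ of the class by the third of the circle that contains $F(\omega)$ modulo
1. Two adjacent points in the same class form a {\em bad pair\/} if a trial gives them
the same color with probability above $\delta$.

\begin{lemma}\label{lem:bad}
Let $\sigma$ be a greedy maximal matching of bad pairs. In the limit, the expected
fraction of matched points is at most $0.03$.
\end{lemma}
\begin{proof}
The matching preserves $X$, $Q$, and $K$. By (iii), $\nu=d_\sigma+\zeta\circ\sigma-\zeta$
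is within distance $\delta$ of a field of low rank over some $C$ with $h(C|K)\leq\tau$.

We first find seeds that nearly determine $\nu$, by greedy column selection (cf.\
\cite{FKV04}). In a class of $C$, suppose that the $\nu(\omega)$ have mean squared
distance $\alpha$ to a space of dimension $k$. We choose points one at a time. Let
$x(\omega)$ be the component of $\nu(\omega)$ orthogonal to the values of $\nu$ at the
chosen points. Suppose that the mean of $\|x(\omega)\|^2$ exceeds $\alpha+\delta^2$.
Then at least $\delta^2$ of it lies in a space of dimension $k$, so the mean of
$\ip{x(\omega)}{x(\omega')}^2$ over independent $\omega,\omega'$ is at least
$\delta^4/k$. Choosing the best $\omega'$ therefore reduces the mean of
$\|x(\omega)\|^2$ by $\Omega(1/k)$. Hence we stop after $O(k)$ choices. Given the seats
of the $O(k)$ vertices involved, the mean conditional variance of $\nu$ is at most
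$\alpha+\delta^2$. A procedure finds a small set that is at least as good by exhaustive
search. Averaged over all the classes, the conditional variance is then at most
$2\delta^2$ in the limit.

Let $X'$ be $X$ refined by the unordered pair $\{C(\omega),C(\sigma\omega)\}$. Its seeds
are those of $X$ together with the sets found for these two classes. Then $\omega$ and
$\sigma\omega$ have the same seeds. Write $\E'$ for conditioning on them, and let
$F'=\E'Z$. The mean square of $F'-F$ is the gain in energy. Since $h(X'|X)\leq2\tau$, the
choice of $X$ bounds this gain by $2\beta\tau+\delta^2=2\delta^2$.

At a matched point, $m=Z(\omega)-Z(\sigma\omega)-1/2-d_\sigma(\omega)$ is always an
integer by \req{eq:d}. Moreover, $m+\nu(\omega)$ does not depend on the seats. We have
\[F(\omega)-F(\sigma\omega)=m+1/2+\E'd_\sigma(\omega)+\mathrm{err},\]
where $\mathrm{err}=(\E'm-m)+(F-F')(\omega)-(F-F')(\sigma\omega)$. Each of these three
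terms has mean square at most $2\delta^2$, so $\mathrm{err}$ has mean square at most
$18\delta^2$. Up to an error of norm $o(1)$, we have $|\E'd_\sigma(\omega)|\leq\eta$. If
the two points get the same color, then $F(\omega)-F(\sigma\omega)$ is at distance more
than $1/6$ from $m+1/2$. By \req{eq:eta}, this forces $|\mathrm{err}|>1/12$, except with
probability $o(1)$. By Markov's inequality, the matched fraction is at most
$144\cdot18\delta^2/\delta\leq0.03$.
\end{proof}

\paragraph{Separating the cells}
Put $b=\lfloor n^{40\gamma}\rfloor$.

\begin{lemma}\label{lem:lists}
Let $I$ be an index on $\Omega_j$, and let $\Gamma$ be a set of adjacent pairs in
$\Omega_j$ computed by a procedure. Suppose that $h(I\circ\sigma\,|\,\Omega_j)\leq2\gamma$
for every matching $\sigma$, of any level, whose pairs lie above pairs in $\Gamma$. Then a
procedure can discard some points and give each remaining point a list of at most $b$
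classes, including the classes of all its remaining $\Gamma$-neighbors. In the limit, the
expected fraction discarded is at most $0.1$.
\end{lemma}
\begin{proof}
We greedily choose a maximal set of arcs along pairs in $\Gamma$, subject to two rules:
each point is incident with at most $b$ arcs, and the arcs leaving a point end in distinct
classes. We discard the points with $b$ incident arcs. The list of any other point consists
of the classes reached by its outgoing arcs. By maximality, the lists are as required.

If a fraction $f$ is discarded, then the average out-degree is at least $fb/2$. Each point
has $n$ copies on level $j+1$. For each arc, we match $\lfloor n/b\rfloor$ unused copies of
its tail with as many unused copies of its head. This gives a matching $\sigma$. Apart from
one bit telling tails from other copies, each outgoing arc contributes at least
$(1-o(1))(\ln b)/b$ to the entropy of $I\circ\sigma$ at its tail. Hence
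$2\gamma\geq h(I\circ\sigma\,|\,\Omega_j)\geq20\gamma\lim\E f$.
\end{proof}

We apply the lemma twice. First we take $I=K$ with all adjacent pairs, which is allowed by
(i). Then we take $I=X$ with the adjacent pairs inside classes of $K$. This is allowed by
\req{eq:X} and (ii), since
$h(X\circ\sigma\,|\,\Omega_j)\leq h(X|Q)+h(Q\circ\sigma\,|\,Q)\leq2\gamma$. We also discard
the matched points from Lemma~\ref{lem:bad}, leaving no bad pair. For infinitely many
inputs, at least half the points remain in expectation.

\paragraph{The independent set}
Each vertex picks one of its points at random. We mark each class of $K$ and each class of
$X$ independently with probability $1/(2b)$. A vertex {\em survives\/} if its point was not
discarded, both its classes are marked, and no other class on its two lists is marked. We
expect at least $n/(32b^2)$ survivors. Adjacent survivors are in the same class of $K$ by
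the first list, hence in the same class of $X$ by the second, and they do not form a bad
pair.

We run $r=\lceil3\ln n/\ln(1/\delta)\rceil$ independent trials in each class of $X$, and
color each survivor by its sequence of $r$ colors. This uses $3^r\leq3n^\gamma$ colors. An
edge between survivors is monochromatic with probability at most $\delta^r\leq n^{-3}$. We
delete the ends of all such edges and output the largest color class. For large $n$, its
expected size is at least
\[\frac{n/(32b^2)-1}{3n^\gamma}\geq n^{1-82\gamma}\geq n^{1-\eps}.\]
This is what Lemma~\ref{lem:progress} asks for. It remains to prove
Proposition~\ref{prop:cells}.

\section{Sparse cuts and commuting projections}\label{sec:split}
Let $I$ and $J$ be two partitions of a set of $N$ points. Any non-empty set $S$ of points
defines a bipartite multigraph. Its {\em nodes\/} are the classes of $I$ and the classes of
$J$ that meet $S$, and each $\omega\in S$ is an edge between $I(\omega)$ and $J(\omega)$.
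Let $M$ be its random walk operator. It is self-adjoint with respect to the stationary
distribution $\mu(a)=\deg(a)/(2|S|)$. For a start node $a$, let $f_k=M^k(1_a/\mu(a))$ be the
density after $k$ steps. We say that $S$ is {\em $(t,A)$-mixing\/} if $\|f_t\|^2\leq A$ for
every start node. By Cauchy--Schwarz, this implies
\begin{equation}\label{eq:mix}
M^{2t}(a,a')\leq A\,\mu(a')\quad\text{for all nodes $a,a'$}.
\end{equation}

\begin{lemma}\label{lem:split}
Let $1/\alpha$ be a fixed positive integer. For some $A=O(1)$ and $t=O(\log\log N)$, we can
in polynomial time split the points into $(t,A)$-mixing parts so that each class of $I$ or
$J$ meets at most $N^{3\alpha}\ln N+1$ parts.
\end{lemma}
\begin{proof}
Choose $t$ minimal with $(1+\alpha)^t\geq\ln(2N)$, and choose $A>8$ with
$A^\alpha\geq16\cdot8^{3\alpha}$. Suppose that $S$ is not mixing. We will find a non-empty
proper subset $S'$ such that each class meeting $S'$ keeps at least a fraction
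$(|S'|/|S|)^{3\alpha}$ of its points from $S$.

Take a start node with $\|f_t\|^2>A$. The norms $\|f_k\|$ are non-increasing, and
$\|f_0\|^2\leq2N$. By the choice of $t$, there is a $k<t$ such that $T=\|f_{k+1}\|^2$
satisfies $T>A$ and $\|f_k\|^2\leq T^{1+\alpha}$. Put $f=f_k+f_{k+1}$. The two terms are
supported on opposite sides, so $f$ has mean 2, $\|f\|^2\leq2T^{1+\alpha}$, and
$\ip f{Mf}=2T$. Let $g=\max\{f-T/4,0\}$. Its support has measure at most $8/T$. From
$g(a)g(a')\geq f(a)f(a')-(f(a)+f(a'))T/4$ we get $\ip g{Mg}\geq T$. For a random edge $aa'$,
Cauchy--Schwarz now gives
\[\E\min\{g(a),g(a')\}^2\geq\frac{\ip g{Mg}^2}{\E\max\{g(a),g(a')\}^2}
\geq\frac{T^2}{2\|g\|^2}\geq\frac{T^{-2\alpha}}8\|g\|^2.\]
Put $\theta=T^{-2\alpha}/16$. Integrating over thresholds $\lambda>0$, we find a non-empty
set $U=\{g^2>\lambda\}$ that spans at least $\theta\sum_{a\in U}\deg(a)$ edges. We
repeatedly delete from $U$ any node $a$ with fewer than $\theta\deg(a)$ edges to the rest of
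$U$. Some edges must remain, and they form $S'$. We have $|S'|/|S|\leq8/T<1$ and
$\theta\geq(8/T)^{3\alpha}$, as desired.

We recurse on $S'$ until we reach a mixing set. The fractions multiply, so each class meeting
the final set keeps at least a fraction $N^{-3\alpha}$ of the points it started with. We
remove this set as a part and start again on the remaining points. Each part meeting a class
removes at least a fraction $N^{-3\alpha}$ of what is left of it, and the bound follows.
\end{proof}

Mixing lets us trace any correlation between two low-rank fields to a common source.

\begin{lemma}\label{lem:common}
Let $x$ have low rank over $I$, let $y$ have low rank over $J$, and let $s>0$. Then there is
a $z\in L(\{I,J\},s)$ with $\|z\|\leq\|y\|$ and $\ip xz=\ip xy$.
\end{lemma}
\begin{proof}
We work on a level where $x,y,I,J$ are all defined. With $\alpha$ small enough,
Lemma~\ref{lem:split} gives an index $C$ with mixing classes and $h(C|I),h(C|J)\leq s$. We
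define $z$ on one class $S$ of $C$. Let $D$ be a small bound on the two ranks.

For a node $a$ of $I$, consider the operator $\sum_\omega x(\omega)\otimes x(\omega)$ on
polynomials, summed over the edges $\omega$ at $a$. Let $U_a$ be spanned by its eigenvectors
with eigenvalue at least $1/n$. Then $\dim U_a\leq D$, each of these $x(\omega)$ is within
$n^{-1/2}$ of $U_a$, and the unit vectors in $U_a$ have weight $n^{O(1)}$. For the nodes of
$J$ we do the same with $y$. Let $\Pi_a$ be the projection on $U_a$, and let
$\bar\Pi=\sum_a\mu(a)\Pi_a$. This operator has trace at most $D$.

Put $k=A(D\ln n)^{2t}$, which is small. Let $Y$ be spanned by the eigenvectors of $\bar\Pi$
with eigenvalue at least $1/k$. Then $\dim Y\leq kD$, and the unit vectors in $Y$ have weight
$n^{O(1)}$. We let $z(\omega)$ be the projection of $y(\omega)$ on $Y$. Thus $z$ is a field
of low rank over $C$ with $\|z\|\leq\|y\|$.

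Let $R$ be the projection on $Y^\perp$, and put $B_a=R\Pi_aR$. We view $B$ as a function on
the nodes, with the Frobenius inner product on its values. Then $\|B\|^2\leq D$, and
$\ip{B_a}{B_{a'}}=\|\Pi_aR\Pi_{a'}\|_F^2\geq0$ for all $a,a'$. Using Jensen's inequality on
the spectrum of $M$, and then \req{eq:mix}, we get
\[\ip B{MB}^{2t}\leq D^{2t-1}\ip B{M^{2t}B}\leq D^{2t-1}A\,\|R\bar\Pi R\|_F^2
\leq AD^{2t}/k=(\ln n)^{-2t}.\]
So the mean of $\|\Pi_aR\Pi_{a'}\|_F^2$ over the edges $aa'$ is at most $1/\ln n$. Since
$x(\omega)$ and $y(\omega)$ have bounded norm, the mean of $|\ip{x(\omega)}{Ry(\omega)}|$
over $S$ is $o(1)$, uniformly in $S$. Hence $\ip x{y-z}=0$.
\end{proof}

\paragraph{Commuting projections}
For a finite set $\cI$ of indices, we define
\[\cS(\cI)=\bigcap_{s>0}\overline{L(\cI,s)}.\]
By \req{eq:add}, this is a closed subspace of $\cH$. It contains the constant field $1$. We
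think of it as what is known to every index in $\cI$. Let $P_\cI$ be the projection on it.

\begin{lemma}\label{lem:commute}
We have $P_\cJ P_\cI=P_{\cI\cup\cJ}$. In particular, all these projections commute, and
$\cS(\cI)\cap\cS(\cJ)=\cS(\cI\cup\cJ)$.
\end{lemma}
\begin{proof}
Write $\cS=\cS(\cI\cup\cJ)$ and $L_s=L(\cI\cup\cJ,s)$. Since $\cS$ lies in both $\cS(\cI)$
and $\cS(\cJ)$, it suffices to show that any $x\in\cS(\cI)$ orthogonal to $\cS$ is orthogonal
to any $y\in\cS(\cJ)$.

As $s$ decreases to $0$, the distance from $x$ to $L_s$ increases to some
$\lambda\leq\|x\|$. Take $w_s\in L_s$ with $\|x-w_s\|\to\lambda$. By \req{eq:add}, we have
$(w_s+w_{s'})/2\in L_{s+s'}$, so the parallelogram law shows that $w_s$ converges. The limit
is in $\cS$, and therefore $\lambda=\|x\|$. As $L_s$ is closed under scaling, it follows that
$\ip x{z_s}\to0$ for any bounded family $z_s\in L_s$.

Now take $x_s\in L(\cI,s)$ and $y_s\in L(\cJ,s)$ within distance $s$ of $x$ and $y$.
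Lemma~\ref{lem:common} gives a bounded family $z_s\in L_{2s}$ with
$\ip{x_s}{y_s}=\ip{x_s}{z_s}$. Letting $s\to0$, we get $\ip xy=0$.
\end{proof}

\section{Unwinding the circle}\label{sec:unwind}
A {\em forecast\/} consists of an index $I$ and a field $e$, its {\em error}, whose values are
bounded local functions. We require that $\phi(\omega)=c(v(\omega))-e(\omega)$ modulo 1 takes
values in $\frac1{2p}\mathbb Z/\mathbb Z$, and that the function $\phi(\omega)$ depends only on
$I(\omega)$. Two forecasts {\em agree\/} if at each point we have
$|e(\omega)-e'(\omega)|<1/4$ unless one of $O(1)$ edges is violated.

For a matching $\pi$, let $I_\pi$ be $v\circ\pi$ refined by a bit telling whether the point is
matched. By \req{eq:d}, the pair $(I_\pi,d_\pi)$ is a forecast: a neighbor predicts the place
opposite its own. The next lemma is the heart of the proof.

\begin{lemma}\label{lem:square}
If the forecasts $(I,e)$ and $(I',e')$ agree, then $(1-P_I)(1-P_{I'})(e-e')=0$.
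\end{lemma}
\begin{proof}
Write $P=P_I$ and $P'=P_{I'}$. Let $N_k$ be multiplication by the indicator of $\phi=k$. This
is a projection on $\cH$, and $\sum_kN_k=1$. If $x$ has low rank over $C$, then $N_kx$ has low
rank over $(C,I)$. So $N_k$ maps $\cS(I)$ into itself, and hence commutes with $P$. We define
$N'_{k'}$ likewise from $\phi'$. Together with Lemma~\ref{lem:commute}, this shows that
\begin{equation}\label{eq:families}
\text{each of $P'$ and the $N_k$ commutes with each of $P$ and the $N'_{k'}$.}
\end{equation}
Call a pair $(k,k')$ {\em far\/} if $|[k'-k]|\geq1/4$. We have $e-e'\equiv\phi'-\phi$ modulo 1.
By agreement and \req{eq:zero}, it follows that $N_kN'_{k'}=0$ for far pairs, and that
$e-e'=\sum_{k,k'}[k'-k]\,N_kN'_{k'}1$. Using \req{eq:families} and $P1=P'1=1$, we get
\[(1-P)(1-P')(e-e')=\sum_{k,k'}[k'-k]\;\big((1-P')N_kP'\big)\big((1-P)N'_{k'}P\big)1.\]
For any numbers $t_k$, the identity $\sum_kN_k=1$ gives
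\[\sum_kt_k\,(1-P')N_kP'=\sum_{k,l}(t_k-t_l)\,N_kP'N_lP'.\]
Applying this to both factors, we rewrite our vector as
\[\sum_{k,l,k',l'}\big([k'-k]-[k'-l]-[l'-k]+[l'-l]\big)\;
\big(N_kP'N_lP'\big)\big(N'_{k'}PN'_{l'}P\big)1.\]
Every term vanishes. If one of the four pairs in $\{k,l\}\times\{k',l'\}$ is far, then
\req{eq:families} lets us interleave the two products so that the two corresponding projections
are adjacent, and their product is zero. If no pair is far, then the coefficient is an integer
of absolute value below 1.
\end{proof}

We can now correct any number of forecasts simultaneously.

\begin{lemma}\label{lem:lift}
Let $(I_1,e_1),\ldots,(I_m,e_m)$ be forecasts that agree pairwise. Write $P_l=P_{I_l}$ and put
\begin{equation}\label{eq:xi}
\xi=\sum_{l=1}^mP_1\cdots P_{l-1}(1-P_l)e_l.
\end{equation}
Then $\xi-e_k\in\cS(I_k)$ for every $k$.
\end{lemma}
\begin{proof}
By Lemmas \ref{lem:commute} and \ref{lem:square},
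\[(1-P_k)\xi=\sum_lP_1\cdots P_{l-1}(1-P_l)(1-P_k)e_k
=(1-P_1\cdots P_m)(1-P_k)e_k=(1-P_k)e_k.\]
\end{proof}

\begin{lemma}\label{lem:gradient}
Let $\pi_1,\ldots,\pi_m$ be matchings on $\Omega_j$, and let
$\cB=\{I_{\pi_1},\ldots,I_{\pi_m}\}$. There is a $\xi\in\cH$, which is a limit of fields of level
$j$, such that for every matching $\sigma$ of any level,
\[d_\sigma+\xi\circ\sigma-\xi\in\cS(\cB)+\cS(\cB)\circ\sigma.\]
\end{lemma}
\begin{proof}
The forecasts $(I_l,e_l)=(I_{\pi_l},d_{\pi_l})$ agree pairwise since $2\eta<1/4$. We define
$\xi$ by \req{eq:xi}.

Given $\sigma$, we get a second family of forecasts by first following $\sigma$. Their errors are
$e'_l=d_\sigma+e_l\circ\sigma$. Their indices $I'_l$ are $I_l\circ\sigma$ refined by a bit telling
whether $\sigma$ matches the point, so $\cS(I'_l)=\cS(I_l)\circ\sigma$. When no edge is violated,
two errors from the same family differ by at most $2\eta$, and two from different families by at
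most $3\eta$. By \req{eq:eta}, we have $3\eta<1/4$. Hence Lemma~\ref{lem:lift} applies to all $2m$
forecasts, giving a vector $\xi^*$.

For every $l$, both $\xi^*-e_l$ and $\xi-e_l$ are in $\cS(I_l)$. By Lemma~\ref{lem:commute},
$\xi^*-\xi\in\cS(\cB)$. Likewise, both $\xi^*-e'_l$ and $(d_\sigma+\xi\circ\sigma)-e'_l$ are in
$\cS(I_l)\circ\sigma$, so $\xi^*-d_\sigma-\xi\circ\sigma\in\cS(\cB)\circ\sigma$. Subtracting, we
get the stated relation.

Finally, let $x$ be a field close to $\xi$, of level $j+k$. Let $x'$ be obtained by exchanging
these last $k$ coordinates with $k$ new ones. The exchange is a unitary operator that preserves each
$e_l$ and each $\cS(I_l)$, so it fixes $\xi$. Thus $\|x-x'\|\leq2\|x-\xi\|$. The average of $x$ over
its last $k$ coordinates has level $j$, and it is at distance $\|x-x'\|/\sqrt2$ from $x$.
\end{proof}

\section{Growing the cells recursively}\label{sec:cells}
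We are now ready to prove Proposition~\ref{prop:cells}.

\paragraph{The coarse index}
For a finite non-empty set $\cB$ of indices of the form $I_\pi$, let $\kappa(\cB,s)$ be the supremum
of $h(C)$ over the indices $C$ with $h(C|I)\leq s$ for all $I\in\cB$. Let
$\kappa(\cB)=\inf_{s>0}\kappa(\cB,s)\in[0,1]$. This measures the information common to the neighbors
chosen by $\cB$. We fix a $\cB$ for which $\kappa=\kappa(\cB)$ is within $\gamma$ of the infimum over
all such sets. Let $\Omega_j$ be a level containing its matchings, let $\xi$ be given by
Lemma~\ref{lem:gradient}, and put
\[\ell=3^{\lceil(j+2)/\gamma\rceil}.\]
Note that all of this is fixed before $\tau$.

Given $\tau$, let $\lambda=\min\{\gamma/3,\ \tau/(8\ell+4)\}$. Choose $0<s\leq\lambda$ with
$\kappa(\cB,2s)\leq\kappa+\lambda$. Let $K$ be an index with $h(K)\geq\kappa-\lambda$ and
$h(K|I)\leq s$ for all $I\in\cB$. Then
\begin{equation}\label{eq:max}
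h(C,K)\leq\kappa+\lambda\quad\text{whenever $h(C|I)\leq s$ for all $I\in\cB$}.
\end{equation}
Consider any matching $\sigma$. By the choice of $\cB$, there is a $C$ with
$h(C)\geq\kappa-\gamma-\lambda$ and $h(C|I)\leq s$ for all $I\in\cB\cup\{I_\sigma\}$. By \req{eq:max},
$h(K|C)\leq\gamma+2\lambda$. Therefore
\[h(K\circ\sigma\,|\,v)=h(K|I_\sigma)\leq\gamma+2\lambda+s\leq2\gamma,\]
which proves (i).

For every $C$ as in \req{eq:max}, we also get $h(C|K)\leq2\lambda$. Hence $\cS(\cB)$ lies in the closure
of $L(K,2\lambda)$. Say that a field is {\em $t$-close\/} if it is within distance $t\lambda$ of a field
in $L(K,4t\lambda)$. By \req{eq:add}, the values of $t$ add up when we add or subtract fields. Composition
with a matching that preserves $K$ does not change $t$. We fix a field $\tilde\xi$ of level $j$ within
distance $\lambda/3$ of $\xi$. Then Lemma~\ref{lem:gradient} implies that
\begin{equation}\label{eq:close}
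d_\sigma+\tilde\xi\circ\sigma-\tilde\xi\ \text{ is $1$-close for every matching $\sigma$ preserving $K$.}
\end{equation}

\paragraph{Recursion}
We maintain an index $Q$ refining $K$, a {\em root\/} $\rho(\omega)\in\Omega_j$ depending only on
$Q(\omega)$, walks $W(\omega)$, and an integer $t$. As before, $\zeta$ is the sum of $d$ along the walks.
We have the following invariants:
\begin{enumerate}
\item[(iv)] The walk $W(\omega)$ leads from $v(\omega)$ to $v(\rho(\omega))$ and has length at most $t$.
\item[(v)] The field $g=\zeta+\tilde\xi\circ\rho-\tilde\xi$ is $t$-close.
\end{enumerate}
We start with $Q=(\Omega_j,K)$, with $\rho$ the projection on $\Omega_j$, with empty walks, and with $t=0$.
Then $g=0$ and $h(Q)\leq j+2$. At any stage, if a matching $\sigma$ preserves $K$, then \req{eq:close} and
(v) show that
\begin{equation}\label{eq:w}
w=(d_\sigma+\tilde\xi\circ\sigma-\tilde\xi)+g\circ\sigma-g
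=d_\sigma+\zeta\circ\sigma-\zeta+\tilde\xi\circ\rho\circ\sigma-\tilde\xi\circ\rho
\end{equation}
is $(2t+1)$-close.

\begin{lemma}\label{lem:merge}
If (ii) fails, then we can decrease $h(Q)$ by at least $\gamma$ while maintaining the invariants with $3t+1$
in place of $t$.
\end{lemma}
\begin{proof}
Let $\sigma$ preserve $K$ and have $h(Q\circ\sigma\,|\,Q)>\gamma$. Take a field $z$, of low rank over an
index $C$, that witnesses that $w$ in \req{eq:w} is $(2t+1)$-close. We work on a level, with $N$ points, where
all these objects are defined, and we use a tape on which none of them depends.

Each cell will attach itself to another cell, and we correlate the choices as in Li and El Gamal \cite{LE18}.
Let $\mu(a)$ be the fraction of points in cell $a$. Let $\mu(a'|a)$ be the fraction of the points of $a$ that
$\sigma$ maps into $a'$. Each cell $a'$ gets an independent exponential variable $T_{a'}$ with mean 1. Each cell
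$a$ picks the $a'$ that minimizes $T_{a'}/\mu(a'|a)$. The choice has distribution $\mu(\cdot|a)$, and the minimum
$m_a$ is exponential with mean 1. Then $a$ picks as its representative a uniformly random one of its points that
$\sigma$ maps into $a'$. The representative is thus uniform in $a$. Let $\omega^*$ be the representative of
$Q(\omega)$. We define
\[Q'(\omega)=Q(\sigma\omega^*)\quad\text{and}\quad\rho'(\omega)=\rho(\sigma\omega^*).\]
Since $K(\sigma\omega^*)=K(\omega^*)=K(\omega)$, the index $Q'$ refines $K$. The new walk follows $W(\omega)$, then
$W(\omega^*)$ backwards, then the edge from $\omega^*$ to $\sigma\omega^*$ if there is one, and finally
$W(\sigma\omega^*)$. This gives (iv).

By \req{eq:w}, the new field in (v) is $g(\omega)+w(\omega^*)$. Averaged over the new tape, $\omega^*$ is a uniform
point, so $w(\omega^*)-z(\omega^*)$ has the same norm as $w-z$. The field $z(\omega^*)$ has low rank over
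$C^*(\omega)=C(\omega^*)$. Averaged over the new tape, $(C^*,K)$ is distributed as $(C,K)$. Fixing the tape cannot
increase the expected conditional entropy, so $h(C^*|K)\leq h(C|K)$. Hence $w(\omega^*)$ is $(2t+1)$-close, and (v)
follows.

It remains to bound $h(Q')$. Give cell $a'$ the mass $f(a')=\mu(a')/(T_{a'}+1/N)$. By Gibbs' inequality, $H(Q')$ is at
most $\ln\sum_{a'}f(a')$ plus the mean of $-\ln f(Q'(\omega))$. The expected total mass is $O(\ln N)$. If $a$ picks
$a'$, then $\mu(a'|a)\geq1/N$, so $T_{a'}+1/N\leq\mu(a'|a)(m_a+1)$. Taking expectations over the new tape, we get
\[\E H(Q')\leq\sum_{a,a'}\mu(a)\mu(a'|a)\ln\frac{\mu(a'|a)}{\mu(a')}+O(\ln\ln N)
=H(Q)-H(Q\circ\sigma\,|\,Q)+O(\ln\ln N).\]
Thus $h(Q')\leq h(Q)-\gamma$.
\end{proof}

After at most $(j+2)/\gamma$ applications of Lemma~\ref{lem:merge}, condition (ii) holds, and we have $t\leq\ell$. The
cells and walks come from finitely many procedures run in succession, hence from one procedure. If $\sigma$ preserves
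$Q$, then $\rho\circ\sigma=\rho$, so the field in \req{eq:w} is $d_\sigma+\zeta\circ\sigma-\zeta$. It is
$(2\ell+1)$-close, which gives (iii) by the choice of $\lambda$. This completes the proof of
Proposition~\ref{prop:cells}. With Section~\ref{sec:alg} and Lemma~\ref{lem:progress}, we have proved our main result.

\begin{theorem}\label{thm:main}
Fix $p/q<12/5$ and $\eps>0$. Given an $n$-vertex graph that has a circular $p/q$-coloring, a randomized algorithm finds,
with high probability, a proper coloring with $O(n^\eps)$ colors in time $2^{2^{(\log\log n)^{O(1)}}}$.
\end{theorem}

A homomorphism to $C_7$ is a circular $7/3$-coloring, and every longer odd cycle maps to $C_7$.

\begin{corollary}
For every fixed $\eps>0$, a graph with a homomorphism to an odd cycle of length at least $7$ can be colored with
$O(n^\eps)$ colors in randomized time $2^{2^{(\log\log n)^{O(1)}}}$.
\end{corollary}

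The time bound keeps its form if $n$ is replaced by a quasi-polynomial in $n$. So $O(n^\eps)$-coloring these graphs is not
NP-hard, even under quasi-polynomial reductions, unless all of NP can be solved in randomized time
$2^{2^{(\log\log n)^{O(1)}}}$.

\section{Relation to general 3-coloring}
General 3-coloring is the case $\eta=1/6$. Section~\ref{sec:split} makes no use of $\eta$, so the projections commute for
3-colorable graphs as well. The step that does not carry over is Lemma~\ref{lem:square}. Two neighbors of a vertex can now
have any two colors, and with $(k,l,k',l')=(0,\frac13,0,\frac23)$, the integer coefficient in its proof is $1$. For $C_5$ we
have $\eta=1/10$. Then the forecasts for a single vertex agree, but those from the two ends of an edge may not.

The loss beyond quasi-polynomial time arises in Lemma~\ref{lem:common}, where a rank $D$ becomes
$(D\ln n)^{O(\log\log n)}$. We do not know whether $(D\ln n)^{O(1)}$ would suffice.

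\end{document}
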